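\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\ind}{ind}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[Specified zeros of critical density]
{Fourier interpolation and eigenfunctions with specified zeros of critical density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The solutions of the sphere packing problem in dimensions $8$ and $24$
\cite{Via,CKMRV1} depend on eigenfunctions of the Fourier transform that vanish
on a prescribed infinite family of spheres. So does the sharp sign uncertainty
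principle in dimension $12$ \cite{CG}. Feigenbaum, Grabner, and Hardin
\cite{FGH} constructed such functions in all dimensions divisible by $4$, and
Lee \cite{Lee} used them to bound the sign uncertainty constant. In all these
works the radii are square roots of integers and the functions are integral
transforms of modular or quasimodular forms. The phenomenon appears in its
simplest form in the following result of Radchenko and Viazovska.

\begin{theorem}[Theorems 1 and 2 in \cite{RV}]\label{thm:RV}
The map $f\mapsto\bigl((f(\sqrt n))_{n\ge0},(\widehat f(\sqrt n))_{n\ge0}\bigr)$
is an isomorphism from the even Schwartz functions on $\R$ onto the pairs
$(x_n),(y_n)$ of rapidly decreasing sequences with
$\sum_{n\in\Z}x_{n^2}=\sum_{n\in\Z}y_{n^2}$.
\end{theorem}

Two things hold here at once. The values determine the function, and, apart from
one relation, they can be prescribed freely. Formulas of this type were later
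found with derivatives \cite{CKMRV2}, in higher dimensions \cite{Sto}, and for
zeros of $L$-functions \cite{BRS}. All of them come from modular forms.

General nodes were studied by Ramos and Sousa \cite{RS1}, and then by Kulikov,
Nazarov, and Sodin \cite{KNS}, who found the critical density (see also
\cite{Kul,Adv}). Let $\frac1p+\frac1q=1$, and suppose that the nodes for $f$ have
spacing about $c|x|^{1-p}$ and those for $\widehat f$ about $c|\xi|^{1-q}$. For
$c<\frac12$ the values determine $f$ with a large redundancy, and for
$c>\frac12$ they do not determine $f$. Theorem~\ref{thm:RV} lies exactly on the
border. Lysen \cite{Lys} obtained sufficient conditions for uniqueness on this
border. To our knowledge, however, non-redundant interpolation was known only for
the arithmetic nodes above and for very small perturbations of them. For the nodes
$\sqrt{n+\epsilon_n}$, Ramos and Sousa \cite{RS2} allow
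$|\epsilon_n|\le\kappa n^{-5/4}$ with a small $\kappa$. Their argument depends on
the size of the basis functions, which is studied further in \cite{BBRSS}. They
conjectured that uniqueness persists for all sufficiently small bounded
$\epsilon_n$, and, in a weaker form, for any power decay.

The aim of this paper is to show that non-redundant interpolation requires no
arithmetic structure of the nodes. Let $\phi$ be any regularly increasing function
of power growth, let $\psi$ be its inverse, and suppose that
\begin{equation}\label{eq:nodes}
2\int_0^{\lambda_n}\phi=n+\alpha+o(n^{-1/2}),\qquad
2\int_0^{\mu_n}\psi=n+\beta+o(n^{-1/2})
\end{equation}
with $\alpha+\beta-\frac d4\notin\Z$. We prove that the map
$f\mapsto\bigl((f(\lambda_n))_{n\ge0},(\widehat f(\mu_n))_{n\ge0}\bigr)$, from
radial Schwartz functions on $\R^d$ to pairs of rapidly decreasing sequences, is
a \emph{Fredholm operator of index}
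\[
\left\lfloor\alpha+\beta-\frac d4\right\rfloor
\]
(Theorem~\ref{thm:main}). After a change of finitely many nodes it is an
isomorphism. This gives non-redundant interpolation formulas in every dimension
and for every pair of exponents $p,q$. It also gives Fourier eigenfunctions whose
zeros satisfy no arithmetic condition.

We also find the exact order of the perturbations that Theorem~\ref{thm:RV}
tolerates. Uniqueness persists for $|\epsilon_n|\le\kappa n^{-1/2}$, and it can
fail for $|\epsilon_n|\le\omega_nn^{-1/2}$, however slowly $\omega_n\to\infty$
(Theorems~\ref{thm:stable} and~\ref{thm:sharp}). This disproves both forms of the
conjecture of Ramos and Sousa.

The idea of applying Wirtinger's inequality to both $f$ and $\widehat f$ is due to
\cite{KNS}. At the critical density the main terms in that argument cancel. We
keep the next term, which has a sign, much as in the positive commutator method
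of scattering theory \cite{Mou}. The counterexample is modelled on the potentials
of von Neumann and Wigner \cite{vNW}.

The paper is organised as follows. In Section~\ref{sec:ineq} we prove a sampling
inequality that holds uniformly for all nodes of critical density. In
Section~\ref{sec:index} we use the uniformity to carry the index from one system
of nodes to another, and compute it from two examples. Modular forms enter only
there, through the vanishing of one space of forms. Section~\ref{sec:displaced}
treats displaced zeros, and Section~\ref{sec:examples} contains examples.
Appendix~\ref{sec:app} lists the standard facts that we use.

\subsection*{Notation}
We put $\widehat f(\xi)=\int f(x)e^{-2\pi i\langle x,\xi\rangle}dx$,
$D=\frac1{2\pi i}\nabla$, $r=|x|$, $\rho=|\xi|$, and
$\langle x\rangle=(1+|x|^2)^{1/2}$. The space of radial Schwartz functions on
$\R^d$ is $\cS$, and we write $f(r)$ for the value at radius $r$. The $L^2$ norm
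is normalised by $\|f\|^2=\int_0^\infty|f(r)|^2r^{d-1}dr$. The norms
$\|f\|_{(k)}=\|\langle x\rangle^kf\|+\|\langle\xi\rangle^k\widehat f\|$ define the
topology of $\cS$, in which bounded sets are relatively compact. The space $\fs$
of rapidly decreasing sequences $(y_n)_{n\ge0}$ has the norms
$\|y\|_{(k)}^2=\sum(n+1)^{2k}|y_n|^2$. A map is Fredholm if its kernel and cokernel
have finite dimension, and its index is the difference of these dimensions. We fix
a smooth non-decreasing function $\chi$ with $\chi=0$ on $(-\infty,1]$ and
$\chi=1$ on $[2,\infty)$.

\section{A sampling inequality at the critical density}\label{sec:ineq}

In this section we bound a function by its samples, up to a compact error
(Proposition~\ref{prop:ineq}). We first show that a function with small samples
is locally close to a multiple of one particular oscillation. We then show that
$f$ and $\widehat f$ cannot both have this form.

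A \emph{gauge} is a smooth increasing bijection $\phi$ of $(0,\infty)$ such that
$g(u)=\log\phi(e^u)$ has $g'$ bounded above and below by positive constants, and
has all higher derivatives bounded. Its inverse $\psi$ is again a gauge. Let
$\alpha,\beta$ be smooth real functions for which $(r\partial_r)^j\alpha$ and
$(\rho\partial_\rho)^j\beta$ are bounded for each $j\ge0$, and set
\[
s(r)=2\int_0^r\phi-\alpha(r),\qquad t(\rho)=2\int_0^\rho\psi-\beta(\rho).
\]
Since $\int_0^r\phi+\int_0^{\phi(r)}\psi=r\phi(r)$, we have
\begin{equation}\label{eq:Theta}
\Theta(r):=2r\phi(r)-s(r)-t(\phi(r))-\frac d4=\alpha(r)+\beta(\phi(r))-\frac d4 .
\end{equation}
We call $(\phi,\alpha,\beta)$ a \emph{frame} if the distance from $\Theta(r)$ to
$\Z$ is bounded below. The \emph{structure constants} of the frame are $d$, the
bounds just mentioned, and a bound for $|g(0)|$.

Given sequences $\lambda_n,\mu_n\ge0$ ($n\ge0$), we put
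\[
Rf=\bigl((f(\lambda_n))_n,(\widehat f(\mu_n))_n\bigr),\qquad
\epsilon_n=s(\lambda_n)-n,\qquad\epsilon_n'=t(\mu_n)-n,
\]
where $\epsilon_n,\epsilon_n'$ are only used for large $n$. Throughout the section
we assume
\begin{equation}\label{eq:slow}
|r\alpha'(r)|\le\kappa,\qquad|\rho\beta'(\rho)|\le\kappa
\end{equation}
for some $\kappa\le1$, and $a$ is a parameter that is large in terms of the
structure constants. Implied constants depend only on $a$ and the structure
constants.

\subsection{Reduction to the integers}
We use the Weyl calculus and the norms $\|\cdot\|_m$ of Appendix~\ref{sec:app}.
Put
\[
M_1(r)=\frac{\phi(r)^{2a-1}}{r\phi'(r)}\asymp\phi(r)^{2a-2},\qquad
M_2(\rho)=\frac{\rho^{2a}}{\psi(\rho)^2}.
\]
In symbols and weights, $r,\rho,\phi=\phi(r),\psi=\psi(\rho),M_1,M_2$ denote
smooth positive radial functions obtained by a modification in the unit ball. The
factors $|x|^2$ and $|\xi|^2$ are left unchanged. Define the weights
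\[
h=\langle x\rangle^{-1}\langle\xi\rangle^{-1},\qquad m=\phi^a+\rho^a,\qquad
w=\frac{\phi^a}{\sqrt{r\phi}}+\frac{\rho^a}{\sqrt{\rho\psi}},
\]
and the symbols
\begin{align*}
b_1&=M_1(|\xi|^2-\phi^2),&e_1&=\phi^{a-2}(|\xi|^2-\phi^2),\\
b_2&=M_2(|x|^2-\psi^2),&e_2&=\rho^a\psi^{-2}(|x|^2-\psi^2).
\end{align*}
By distinguishing $\rho\le\phi(r)$ from $\rho\ge\phi(r)$, we see that for large $a$
\begin{equation}\label{eq:m}
\phi^{a-2}\langle\xi\rangle^2+\rho^a\psi^{-2}\langle x\rangle^2\lesssim m .
\end{equation}
Hence $b_j\in S(m^2)$ and $e_j\in S(m)$. Also $mh\gtrsim1$ and $w\gtrsim1$. On a
region where $x$ is bounded we have $mh\gtrsim\langle\xi\rangle^2$, and on a region
where $\xi$ is bounded we have $mh\gtrsim\langle x\rangle^2$.

Choose $r_*\ge1$ so that $s\asymp r\phi$, $s'\asymp\phi$, $t\asymp\rho\psi$, and
$t'\asymp\psi$ for $r,\rho\ge r_*$. For $f\in\cS$ let $u=r^{(d-1)/2}f$ and
$v=\rho^{(d-1)/2}\widehat f$. Define Schwartz functions $F,G$ on $\R$ by
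\[
F(s(r))=\chi(r/r_*)\sqrt{M_1s'}\,u(r),\qquad
G(t(\rho))=\chi(\rho/r_*)\sqrt{M_2t'}\,v(\rho)
\]
for $r,\rho\ge r_*$, and by $0$ elsewhere. Then
\begin{equation}\label{eq:w}
\|f\|_w\asymp\|s^{-1/2}F\|+\|t^{-1/2}G\|+\|f\|,
\end{equation}
where norms of $F$ and $G$ are taken in $L^2(\R)$. We write
\[
PF=F''+\pi^2F,\quad q(F)=\int\bigl(|F'|^2-\pi^2|F|^2\bigr),\quad
\|F\|_\Z^2=\sum_{n\in\Z}|F(n)|^2,
\]
and
\[
\Sigma=\|F\|_\Z+\|G\|_\Z,\qquad\mathcal D=\|\Op(e_1)f\|+\|\Op(e_2)f\|.
\]

\begin{lemma}\label{lem:wirt}
We have $q(F)\ge-C\|F\|_\Z(\|PF\|+\|F\|_\Z)$ with an absolute constant $C$.
\end{lemma}
\begin{proof}
Let $F_1=\sum F(n)\zeta(\cdot-n)$, where $\zeta\in C_c^\infty(-\frac12,\frac12)$
and $\zeta(0)=1$. Then $F-F_1$ vanishes on $\Z$, so $q(F-F_1)\ge0$ by Wirtinger's
inequality. Now use
$q(F)=q(F-F_1)-2\Re\langle PF,F_1\rangle-q(F_1)$.
\end{proof}

\begin{lemma}\label{lem:change}
We have $\|PF\|+\|PG\|\lesssim\mathcal D+\|f\|_{mh}$ and
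\[
4\pi^2\langle\Op(b_1+b_2)f,f\rangle=q(F)+q(G)
+\cO\bigl(\kappa\|f\|_w^2+\|f\|_{mh}^2\bigr).
\]
\end{lemma}
\begin{proof}
Let $f_1=\chi(r/r_*)M_1^{1/2}f$ and $U=r^{(d-1)/2}f_1=(s')^{-1/2}F(s)$. The chain
rule and the formula for the radial Laplacian give
\begin{align*}
(s')^{3/2}(PF)(s)&=U''+\pi^2s'^2U+\cO(r^{-2})U\\
&=r^{(d-1)/2}\Bigl(-4\pi^2(D^2-\phi^2)+\cO(\kappa\phi/r+r^{-2})\Bigr)f_1 .
\end{align*}
Here $\cO(\cdot)$ denotes multiplication by a function, and we have used
$s'=2\phi-\alpha'$ and \eqref{eq:slow}. Since $q(F)=-\int\overline F\,PF\,ds$, it
follows that
\[
q(F)=4\pi^2\langle(D^2-\phi^2)f_1,f_1\rangle
+\cO\bigl(\kappa\|f\|_w^2+\|\phi^{a-1}r^{-1}f\|^2\bigr).
\]
By \eqref{eq:m} we have $\phi^{a-1}r^{-1}\lesssim mh$. The operator
$M_1^{1/2}(D^2-\phi^2)M_1^{1/2}$ differs from $\Op(b_1)$ by multiplication by
$\cO(M_1r^{-2})=\cO(m^2h^2)$. Removing the cutoff changes it by a second order
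operator with compactly supported coefficients, whose symbol is in $S(m^2h^2)$.
This proves the identity for $b_1$ and $F$.

In the same way
$\|PF\|\lesssim\|\phi^{a-2}(D^2-\phi^2)f\|+\|f\|_{mh}$. Indeed, commuting $D^2$
with $\chi(r/r_*)M_1^{1/2}$ and dividing by $s'$ gives an error with symbol in
$S(\phi^{a-2}\langle\xi\rangle/\langle x\rangle)\subset S(mh)$. The operator
$\phi^{a-2}(D^2-\phi^2)$ equals $\Op(e_1)$ modulo the same class.

The statements for $b_2$, $e_2$, and $G$ follow from the same computation applied
to $\widehat f$, with the second term of \eqref{eq:m} in place of the first.
\end{proof}

\subsection{The second order term}
The symbol $b_1+b_2$ vanishes to second order on the hypersurface $\rho=\phi(r)$
and is negative elsewhere, while Lemma~\ref{lem:wirt} says that its operator is
almost non-negative.

\begin{proposition}\label{prop:comm}
We have
\begin{equation}\label{eq:D}
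\mathcal D\lesssim\Sigma+\sqrt\kappa\,\|f\|_w+\|f\|_{mh}.
\end{equation}
Moreover, for every $\delta>0$,
\begin{equation}\label{eq:low}
\|f\|_{mh}\le\delta(\mathcal D+\|f\|_w)+C_\delta\|f\|.
\end{equation}
\end{proposition}
\begin{proof}
Put $\eta=\log(\rho/\phi(r))$. For $|x|,|\xi|\ge1$ regard
$H=\log(\psi(\rho)/r)$ as a function of $\eta$ and $\log r$. All its derivatives
are bounded, $\partial_\eta H\asymp1$, and at $\eta=0$ we have $H=0$ and
$\partial_\eta H=\phi/(r\phi')$. Set
\[
B_0=\frac\phi{r\phi'}(e^{2\eta}-1),\qquad B=1-e^{-2H}.
\]
Both have the sign of $\eta$, and they agree to first order at $\eta=0$. Hence
$|\log(B/B_0)|\le C_1|\eta|$ for all $\eta$, with $C_1$ independent of $a$. Now
\[
-(b_1+b_2)=\phi^{2a}(e^{2a\eta}B-B_0)=\phi^{2a}B_0(e^{\tau\eta}-1),
\qquad|\tau-2a|\le C_1 .
\]
For $2a\ge C_1+1$ this gives
\begin{equation}\label{eq:sign}
-(b_1+b_2)\asymp m^2\min(1,\eta^2)\asymp e_1^2+e_2^2 .
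\end{equation}
If one of $|x|,|\xi|$ is at most $1$ and the other is large, all three quantities
are plainly $\asymp m^2$. So \eqref{eq:sign} holds outside a fixed compact set.

For small $c>0$ the symbol $b=-(b_1+b_2)-c(e_1^2+e_2^2)$ still satisfies
$b\asymp m^2\min(1,\eta^2)$ there. For $|\eta|\le1$, Taylor's formula shows that
$b$ is $\phi^{2a}\eta^2$ times a symbol in $S(1)$ that is bounded below. Thus
$\operatorname{sgn}(\eta)\sqrt b$ agrees outside a compact set with a real symbol
$e_3\in S(m)$. By (W1),
\[
-\Op(b_1+b_2)=c\Op(e_1)^2+c\Op(e_2)^2+\Op(e_3)^2\quad
\text{modulo }\Op S(m^2h^2).
\]
Together with Lemmas~\ref{lem:wirt} and~\ref{lem:change} this yields
\[
\mathcal D^2\lesssim\Sigma(\mathcal D+\|f\|_{mh}+\Sigma)
+\kappa\|f\|_w^2+\|f\|_{mh}^2,
\]
which implies \eqref{eq:D}.

For \eqref{eq:low} we write $mh=mh(1-\chi(|\eta|))+mh\chi(|\eta|)$. The first term
is in $S(wh^{1/2})$, since $h^{-1}\asymp r\phi\asymp\rho\psi$ on its support. By
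\eqref{eq:sign}, the second equals $q_1e_1+q_2e_2$ with $q_j\in S(h)$, up to a
compactly supported symbol. Thus (W1) and (W2) give
\[
\|f\|_{mh}\lesssim\|f\|_{wh^{1/2}}+\sum_{j=1,2}\|\Op(e_j)f\|_h+\|f\|_{mh^2}.
\]
We have $wh^{1/2}\le\delta w+C_\delta$, $mh^2\le\delta mh+C_\delta$, and
$h\le\delta+C_\delta m^{-1}$. Now (W2) and (W3) give \eqref{eq:low}.
\end{proof}

\subsection{The phase of the Fourier transform}
If $PF$ and the samples are small, then $F$ is locally close to a multiple of
$\sin\pi s$, and likewise $G$ to a multiple of $\sin\pi t$. But the Fourier
transform takes $\sin\pi s$ locally to a multiple of $\sin\pi(t+\Theta)$. This is
where the condition on $\Theta$ is used.

\begin{proposition}\label{prop:phase}
We have $\|f\|_w\lesssim\|PF\|+\|PG\|+\Sigma+\|f\|$.
\end{proposition}
\begin{proof}
Let $Z\ge2$ be a large parameter, and let $r_0$ be large in terms of $Z$. Put
\[
\rho_0=\phi(r_0),\quad\ell=\phi'(r_0)^{-1/2},\quad N=r_0\rho_0,\quad
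r=r_0+\ell y,\quad\rho=\rho_0+z/\ell .
\]
Then $r_0/\ell\asymp\ell\rho_0\asymp\sqrt N$. The terms $o(1)$ below refer to
$r_0\to\infty$ with $Z$ fixed, and are uniform for given structure constants.
Taylor's formula and \eqref{eq:Theta} give, for $|y|,|z|\le Z$,
\begin{equation}\label{eq:taylor}
2r\rho-s(r)-t(\rho)=\Theta(r_0)+\frac d4-(y-z)^2+o(1).
\end{equation}

Let $I$ and $J$ be the intervals of values of $s$ and $t$ for $|y|\le Z$ and
$|z|\le Z$. Their lengths are $\asymp Z\sqrt N$. Set
\begin{align*}
E={}&N^{1/4}\bigl(\|PF\|_{L^2(I)}+\|PG\|_{L^2(J)}\bigr)\\
&+N^{-1/4}\bigl(\|F\|_{\ell^2(I\cap\Z)}+\|G\|_{\ell^2(J\cap\Z)}\bigr).
\end{align*}
By variation of constants, $F=A\sin\pi s+A'\cos\pi s+\cO(\int_I|PF|)$ on $I$.
Averaging over the integers in $I$ shows that $A'=\cO_Z(E)$. Thus there are
constants $A,B$ with
\begin{equation}\label{eq:AB}
F=A\sin\pi s+\cO_Z(E)\ \text{ on }I,\qquad
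G=B\sin\pi t+\cO_Z(E)\ \text{ on }J.
\end{equation}

Fix a real $\zeta\in C_c^\infty(-1,1)$ with integral $1$, and put
$u_0(r)=\zeta(y)e^{-i\pi s(r)}$. Let $\mathcal H$ be the Hankel transform
\eqref{eq:hankel}, so that $v=\mathcal Hu$. We claim that for every $K$
\begin{align}
|\mathcal Hu_0(\rho)|&\le C_K\,\ell\,\langle z\rangle^{-K}&&(\rho>0),
\label{eq:tail}\\
\mathcal Hu_0(\rho)&=\ell e^{i\pi t(\rho)}
\bigl(e^{i\pi\Theta(r_0)}\widetilde\zeta(z)+o(1)\bigr)&&(|z|\le Z),
\label{eq:packet}
\end{align}
where $\widetilde\zeta(z)=e^{i\pi/4}\int\zeta(y)e^{-i\pi(y-z)^2}dy$. This is a
Schwartz function with integral $1$.

For $\rho\ge1/r_0$ we insert \eqref{eq:bessel} and obtain two integrals over
$|y|\le1$, with phases $\pi(\pm2r\rho-s(r))$. The amplitudes have bounded
derivatives in $y$, and the phases have bounded derivatives of order at least
two. The first derivative of the phase is $2\pi z+\cO(1)$ for the upper sign. For
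the lower sign it has modulus
$\asymp\ell(\rho+\rho_0)\gtrsim\langle z\rangle+\sqrt N$. Integration by parts
gives \eqref{eq:tail} and shows that the second integral is $o(\ell)$. The first
integral gives \eqref{eq:packet} by \eqref{eq:taylor}. For $\rho<1/r_0$ the kernel
has bounded derivatives in $y$, and $\partial_ys\asymp\sqrt N\asymp|z|$, so
\eqref{eq:tail} holds again.

Let $c_1=\sqrt{M_1s'}(r_0)$ and $c_2=\sqrt{M_2t'}(\rho_0)$. Then
$c_0=c_1/(\ell c_2)\asymp1$. On the two windows we have $c_1u=(1+o(1))F$ and
$c_2v=(1+o(1))G$. Insert \eqref{eq:AB}--\eqref{eq:packet} into
$\int uu_0\,dr=\int v\,\mathcal Hu_0\,d\rho$, and into the same identity for
$\overline{u_0}$. The terms containing $e^{\pm2\pi is}$ or $e^{\pm2\pi it}$
oscillate and contribute $o(1)(|A|+|B|)$. We obtain, for both signs,
\[
\bigl|A+c_0e^{\pm i\pi\Theta(r_0)}B\bigr|\le
C_ZE+\Bigl(\frac CZ+o(1)\Bigr)(|A|+|B|)+\frac{C_K}Z\,T,
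\]
where $T^2=c_2^2\int|v|^2\langle z\rangle^{-2K}dz$, the integral being over all
$\rho>0$. As $|\sin\pi\Theta|$ is bounded below, this gives
$|A|+|B|\le C_ZE+C_KT/Z$ for large $Z$. Let $I',J'$ be the subintervals with
$|y|\le2$ and $|z|\le2$. By \eqref{eq:AB},
\begin{align}
\frac1N&\bigl(\|F\|_{L^2(I')}^2+\|G\|_{L^2(J')}^2\bigr)\notag\\
&\le C_ZN^{-1/2}E^2+\frac{C_K}{Z^2}\,\frac{\rho_0^{2a}}N
\int_0^\infty|v|^2\langle\ell(\rho-\rho_0)\rangle^{-2K}d\rho .\label{eq:local}
\end{align}

We sum \eqref{eq:local} over the points $r_{j+1}=r_j+\ell(r_j)$, starting from a
large $r_1$. The intervals $I'$ and $J'$ cover half-lines, and the intervals $I$
and $J$ have overlap $\cO(Z)$. For $K$ large in terms of $a$,
\[
\sum_j\frac{\rho_j^{2a}}{N_j}\langle\ell_j(\rho-\rho_j)\rangle^{-2K}
\lesssim1+\frac{\rho^{2a}}{\rho\psi(\rho)} .
\]
Indeed, the terms with $\rho/2\le\rho_j\le2\rho$ give the second summand. In the
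other terms $\ell_j|\rho-\rho_j|\gtrsim\sqrt{N_j}\ge\sqrt{\rho_j}$, and the number
of $\rho_j$ below a given bound grows polynomially. By \eqref{eq:w} we get
\[
\|f\|_w^2\le C_Z\bigl(\|PF\|^2+\|PG\|^2+\Sigma^2+\|f\|^2\bigr)+CZ^{-2}\|f\|_w^2,
\]
and it remains to fix $Z$ large enough.
\end{proof}

We can now move the samples from the integers to the nodes.

\begin{proposition}\label{prop:ineq}
For every $k$ there are $k'$ and $\kappa>0$, depending only on $k$ and the
structure constants, with the following property. If \eqref{eq:slow} holds and
$|\epsilon_n|,|\epsilon_n'|\le\kappa n^{-1/2}$ for $n\ge n_0$, then
\[
\|f\|_{(k)}\le C\bigl(\|Rf\|_{(k')}+\|f\|\bigr)\qquad(f\in\cS),
\]
where $C$ depends only on $k$, $n_0$, and the structure constants.
\end{proposition}
\begin{proof}
Choose $a$ so large that $\|f\|_{(k)}\lesssim\|f\|_w$. Lemma~\ref{lem:change},
Proposition~\ref{prop:phase}, and \eqref{eq:D} give
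\begin{equation}\label{eq:sum}
\|f\|_w+\mathcal D\le C\bigl(\Sigma+\sqrt\kappa\,\|f\|_w+\|f\|_{mh}\bigr).
\end{equation}
For large $n\ge n_0$ we have
\[
|F(n)|\le|F(s(\lambda_n))|+\kappa n^{-1/2}\max_{|s-n|\le1}|F'(s)| .
\]
The first term is $\lesssim n^{k'}|f(\lambda_n)|$ for a suitable $k'$. The maximum
is bounded by a constant times the sum of the norms of $F$ and $PF$ in
$L^2(n-1,n+1)$. Each of the remaining finitely many values $F(n)$ is bounded by a
local $H^1$ norm of $f$, hence by a multiple of $\|f\|_{mh}$. The same applies to
$G$, so
\[
\Sigma\le C\|Rf\|_{(k')}+C\kappa(\|f\|_w+\mathcal D)+C(n_0)\|f\|_{mh}.
\]
Insert this into \eqref{eq:sum} and choose $\kappa$ small, independently of $n_0$.
Then apply \eqref{eq:low} with $\delta$ small in terms of $n_0$.
\end{proof}

\section{Determining the index}\label{sec:index}

In this section we show that $R$ is Fredholm and compute its index. We call
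$(\lambda_n),(\mu_n)$ a \emph{critical pair} if \eqref{eq:nodes} holds with a gauge
$\phi$ and constants $\alpha,\beta$ such that $\alpha+\beta-\frac d4\notin\Z$. We
put $\iota=\lfloor\alpha+\beta-\frac d4\rfloor$. The nodes grow like powers of $n$,
so $R:\cS\to\fs\oplus\fs$ is continuous. Proposition~\ref{prop:ineq} applies for
every $k$.

\begin{lemma}\label{lem:closed}
For a critical pair, $R$ has finite dimensional kernel and closed range.
\end{lemma}
\begin{proof}
The $L^2$ unit ball of the kernel is bounded in $\cS$, hence compact. Suppose that
$Rf_j\to y$ with $f_j\perp\ker R$. If $\|f_j\|\to\infty$ along a subsequence, then
$f_j/\|f_j\|$ has a limit point in $\cS$ that has norm $1$, lies in $\ker R$, and
is orthogonal to $\ker R$. This is absurd. So $f_j$ is bounded in $L^2$, hence in
$\cS$, and a limit point $f$ satisfies $Rf=y$.
\end{proof}

\subsection{Two special pairs}
Both pairs in this subsection have $\phi(r)=r$ and
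$\alpha=\beta=\frac d8+\frac14$, so that $\iota=0$.

\begin{proposition}\label{prop:onto}
For $\lambda_n=\mu_n=\sqrt{n+\frac d8+\frac14}$ the map $R$ is surjective.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:closed} it suffices to show that a relation
$\sum c_nf(\lambda_n)+\sum c_n'\widehat f(\lambda_n)=0$ on $\cS$, with
coefficients of polynomial growth, is trivial. Apply it to $e^{i\pi z|x|^2}$ with
$\Im z>0$. We find that the functions
$H_\pm(z)=\sum(c_n\pm c_n')e^{i\pi(n+\alpha)z}$ satisfy
\[
H_\pm(-1/z)=\mp(z/i)^{d/2}H_\pm(z),\qquad|H_\pm(z+2)|=|H_\pm(z)| .
\]
Therefore
\[
V=\log|H_\pm|-\frac d2\log|\theta_{01}\theta_{10}|
\]
is invariant under the group generated by $z\mapsto-1/z$ and $z\mapsto z+2$. It
defines a subharmonic function on the quotient, a sphere punctured at the cusps
$i\infty$ and $1$. At $i\infty$ we have $V\le-\frac\pi4\Im z+\cO(1)$. At the cusp
$1$ write $z=1-1/z'$ with $\Re z'$ bounded. Then
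$|\theta_{01}\theta_{10}|\sim|z'|$, and $H_\pm$ grows at most like a power of
$\Im z'$. So $V\le o(\Im z')$, and $V$ extends subharmonically across both
punctures. By the maximum principle $V\equiv-\infty$, that is, $H_\pm=0$.
\end{proof}

The second pair comes from Sturm comparison, in the spirit of \cite{KNS,Lys}. Let
$\nu=\frac d4-\frac12$, and let $z_0<z_1<\cdots$ be the positive zeros of
$J_\nu-Y_\nu$. By Appendix~\ref{sec:app}, $z_0$ is smaller than the first positive
zero of $J_\nu$, and $z_n/\pi=n+\frac d8+\frac14+\cO(1/n)$.

\begin{proposition}\label{prop:into}
For $\lambda_n=\mu_n=\sqrt{z_n/\pi}$ the map $R$ is injective.
\end{proposition}
\begin{proof}
Let $Q(f)=\int(|\nabla f|^2-4\pi^2|x|^2|f|^2)dx$. By Plancherel's theorem,
$Q(f)+Q(\widehat f)=0$. The functions
\[
U_0=r^{1-d/2}J_\nu(\pi r^2),\qquad U=r^{1-d/2}(J_\nu-Y_\nu)(\pi r^2)
\]
are annihilated by $\Delta+4\pi^2|x|^2$ for $x\ne0$, and $U_0$ is smooth and
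positive for $r\le\lambda_0$. If $f$ vanishes at all $\lambda_n$, integration by
parts on the ball and on each annulus gives
\[
Q(f)=\int_{r<\lambda_0}U_0^2|\nabla(f/U_0)|^2
+\sum_n\int_{\lambda_n<r<\lambda_{n+1}}U^2|\nabla(f/U)|^2\ge0 .
\]
If $Rf=0$, the same holds for $\widehat f$, so $Q(f)=0$. Then $f$ vanishes on the
ball and is a constant multiple of $U$ on each annulus. Since $f'$ is continuous
and the zeros of $U$ are simple, all these constants are $0$.
\end{proof}

\subsection{Joining two pairs}
The next proposition compares two arbitrary critical pairs. We join the beginning
of one to the tail of the other and let the junction recede to infinity.

\begin{proposition}\label{prop:join}
Let $A$ and $B$ be critical pairs in the same dimension. If $R_B$ is Fredholm,
then so is $R_A$, and
\[
\ind R_A-\iota_A\ge\ind R_B-\iota_B .
\]
\end{proposition}
\begin{proof}
For large $L$ put $\chi_L(u)=\chi(L^{-1}\log u)$ for $u>1$, and $\chi_L(u)=0$
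otherwise. Define $\phi_L$ by
\[
g_L=g_A+\chi_L\cdot(g_B-g_A).
\]
We have $\chi_L^{(j)}(u)=\cO(L^{-1}u^{-j})$ for $j\ge1$, and
$g_B-g_A=\cO(u)$ for $u\ge1$. So the $\phi_L$ are gauges with uniform constants.
For large arguments $\phi_L=\phi_B$, and there is a constant $c_L$ such that, for
large $r$ and $\rho$,
\[
2\int_0^r\phi_L=2\int_0^r\phi_B+c_L,\qquad
2\int_0^\rho\psi_L=2\int_0^\rho\psi_B-c_L .
\]
Choose $\alpha^*$ with $|\alpha^*-\alpha_A|\le1$ and
$j=\alpha_B+c_L-\alpha^*\in\Z$. Then choose $\beta^*$ with
$j'=\beta_B-c_L-\beta^*\in\Z$ and
$\lfloor\alpha^*+\beta^*-\frac d4\rfloor=\iota_A$. Thus
$\iota_B=\iota_A+j+j'$. Set
\begin{align*}
\alpha_L(r)&=\alpha_A+\chi_L(\log r)(\alpha^*-\alpha_A),\\
\beta_L(\rho)&=\beta_A+\chi_L(\log\psi_L(\rho))(\beta^*-\beta_A).
\end{align*}
The function $\Theta_L$ stays between $\alpha_A+\beta_A-\frac d4$ and
$\alpha^*+\beta^*-\frac d4$. The second number is congruent to
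$\alpha_B+\beta_B-\frac d4$ modulo $1$, and both lie in $(\iota_A,\iota_A+1)$. So
$(\phi_L,\alpha_L,\beta_L)$ is a frame with structure constants independent of
$L$, and \eqref{eq:slow} holds with $\kappa\to0$ as $L\to\infty$. For large
arguments $s_L=s_B+j$ and $t_L=t_B+j'$.

Define nodes by
\[
\lambda_n^L=\lambda_n^A\ \ (n\le L),\quad
s_L(\lambda_n^L)=n\ \ (L<n<n_L),\quad
\lambda_n^L=\lambda_{n-j}^B\ \ (n\ge n_L),
\]
and define $\mu_n^L$ in the same way with $t_L$ and $j'$. We take $n_L$ so large
that the errors are at most $L^{-1}n^{-1/2}$ for all $n>L$. Then for every $k$ the
inequality of Proposition~\ref{prop:ineq} holds for $R_L$ with constants
independent of $L$, once $L$ is large enough. The map $R_L$ arises from $R_B$ by
deleting and adding finitely many coordinates, with a net gain of $j+j'$. Hence it
is Fredholm of index
\[
i=\ind R_B-j-j'=\ind R_B-\iota_B+\iota_A .
\]

Let $Y\subset\fs\oplus\fs$ be a finite dimensional subspace with
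$Y\cap R_A\cS=0$, and suppose that $i+\dim Y>\dim\ker R_A$. The map
$(f,y)\mapsto R_Lf-y$ on $\cS\oplus Y$ has index $i+\dim Y$. So its kernel contains
an element $(f_L,y_L)$ with
\[
f_L\perp\ker R_A,\qquad\|f_L\|+\|y_L\|_{(0)}=1 .
\]
By the uniform inequality, $f_L$ is bounded in $\cS$ as $L\to\infty$ through the
integers. Let $(f,y)$ be a limit point. Each fixed node of $R_L$ is eventually
that of $R_A$, so $R_Af=y$. Hence $y=0$ and $f\in\ker R_A$. Then $f=0$, which
contradicts the normalisation. Thus the range of $R_A$ has codimension at most
$\dim\ker R_A-i$, which is the assertion.
\end{proof}

Putting these results together we obtain the main theorem.

\begin{theorem}\label{thm:main}
Let $d\ge1$, let $\phi$ be a gauge with inverse $\psi$, and let
$\alpha+\beta-\frac d4\notin\Z$. If $\lambda_n,\mu_n\ge0$ satisfy
\eqref{eq:nodes}, then
\[
R:\cS\to\fs\oplus\fs,\qquad
Rf=\bigl((f(\lambda_n))_{n\ge0},(\widehat f(\mu_n))_{n\ge0}\bigr),
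\]
is Fredholm of index $\lfloor\alpha+\beta-\frac d4\rfloor$.
\end{theorem}
\begin{proof}
The pair of Proposition~\ref{prop:onto} is Fredholm, with $\ind R-\iota\ge0$. By
Proposition~\ref{prop:join} every critical pair is then Fredholm, and
$\ind R-\iota$ has the same value for all of them. The pair of
Proposition~\ref{prop:into} shows that this value is at most $0$.
\end{proof}

\begin{corollary}\label{cor:formula}
After deleting and adding finitely many nodes, the map $R$ of
Theorem~\ref{thm:main} becomes an isomorphism. For the modified nodes there are
$a_n,b_n\in\cS$ such that
\[
f=\sum_nf(\lambda_n)a_n+\sum_n\widehat f(\mu_n)b_n\qquad(f\in\cS),
\]
with convergence in $\cS$, and the values $f(\lambda_n),\widehat f(\mu_n)$ can be
arbitrary rapidly decreasing sequences.
\end{corollary}
\begin{proof}
The linear relations satisfied by the range form a finite dimensional space of
sequences. Choose coordinates on which this space restricts isomorphically, and
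delete them. The new map is surjective. Then add $\dim\ker R$ radii on which its
kernel restricts isomorphically. The resulting map is bijective, and its inverse
is continuous by the open mapping theorem. The functions $a_n,b_n$ are the
preimages of the unit vectors.
\end{proof}

\begin{corollary}\label{cor:eigen}
Let $\lambda_n^2=n+\alpha+o(n^{-1/2})$ with $2\alpha-\frac d4\notin\Z$. The spaces
of radial Schwartz functions on $\R^d$ with $\widehat f=f$, respectively
$\widehat f=-f$, that vanish at all $\lambda_n$ are finite dimensional. The sum of
their dimensions is at least $\lfloor2\alpha-\frac d4\rfloor$.
\end{corollary}
\begin{proof}
For $\phi(r)=r$ and $\mu_n=\lambda_n$, their direct sum is $\ker R$.
\end{proof}

\section{Eigenfunctions with displaced zeros}\label{sec:displaced}

In this section we determine how far the nodes can be moved. The positive result
follows directly from the sampling inequality.

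\begin{theorem}\label{thm:stable}
Suppose that $R$ is injective for a critical pair $(\lambda_n),(\mu_n)$. Then
there is $\kappa>0$ such that it remains injective for all nodes
$\lambda_n',\mu_n'\ge0$ with
\[
|s(\lambda_n')-s(\lambda_n)|+|t(\mu_n')-t(\mu_n)|\le\kappa(n+1)^{-1/2}
\qquad(n\ge0).
\]
If these differences are also $o(n^{-1/2})$, the codimension of the range is
unchanged.
\end{theorem}
\begin{proof}
If the first claim fails, there are perturbations with $\kappa_j\to0$ whose
kernels contain functions $f_j$ with $\|f_j\|=1$. For each $k$,
Proposition~\ref{prop:ineq} applies uniformly to all large $j$. So $f_j$ is
bounded in $\cS$, and a limit point is a non-zero element of $\ker R$. The second
claim follows from Theorem~\ref{thm:main}.
\end{proof}

By Theorem~\ref{thm:RV}, this applies to $d=1$ and $\lambda_n=\mu_n=\sqrt n$. For
these nodes the exponent $\frac12$ is best possible. The reason is that
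$\sin(\pi x^2)\cos(\pi x)$ is a bounded eigenfunction vanishing at all $\sqrt n$,
and small oscillating displacements of its zeros can make it decay.

\begin{theorem}\label{thm:sharp}
Let $\omega_n>0$ and $\omega_n\to\infty$. There are a non-zero real even Schwartz
function $f$ on $\R$ and numbers $\epsilon_n$ with
$|\epsilon_n|\le\omega_nn^{-1/2}$ such that
\[
\widehat f=-f,\qquad f(0)=0,\qquad f(\sqrt{n+\epsilon_n})=0\quad(n\ge1).
\]
\end{theorem}
\begin{proof}
For an even Schwartz function $\Phi$, completing the square shows that the Fourier
transform of $e^{i\pi x^2}\Phi$ is $e^{-i\pi\xi^2}e^{-i\pi(D^2-1/4)}\Phi$. Let
$\Psi$ be a real even Schwartz function, let $p$ be a real even polynomial times
$e^{-\xi^2}$, and put
\[
\Phi=p(D)e^{\frac{i\pi}2(D^2-\frac14)}\Psi,\qquad f_0=\Im(e^{i\pi x^2}\Phi).
\]
Then $e^{-i\pi(D^2-1/4)}\Phi=\overline\Phi$, so $\widehat{f_0}=-f_0$. We fix $p$ so
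that $p(\xi)\cos\frac\pi2(\xi^2-\frac14)-1$ vanishes to order $7$ at
$\pm\frac12$ and $\pm\frac32$.

\emph{The choice of $\Psi$.} Let $W(x)=1+\sum_j\chi(x/t_j)$, where $t_1\ge2$,
$t_{j+1}\ge t_j^2$, and the $t_j$ grow so fast that
$W(\sqrt n+1)/\omega_n\to0$. Let $X$ be large and $\varrho=X+|x|$. All constants
below are independent of $X$. Write $g\in\cO_\tau$ if
$|g^{(i)}|\le C_i\varrho^{-\tau-i}$ for all $i\ge0$. For $x\ge0$ define
\begin{gather*}
B=-\tfrac14\chi(x/X),\qquad\gamma(x)=\int_0^x\chi(y/X)\frac{W(y)}y\,dy,\\
\sigma=\chi(2x/X)x^{-5},\qquad A(x)=\exp\Bigl(-\int_0^xK\Bigr),
\end{gather*}
where $K\in\cO_{0.9}$ vanishes on $[0,X/2]$ and will be chosen below. Extend
$B,\gamma,K$ as odd functions, and set
\[
\Psi=A\,\Pi,\qquad\Pi=(1+B\sin2\varphi)\cos\varphi,\qquad\varphi=\pi x+\gamma(x).
\]
Then $\Psi=\sum_{j=\pm1,\pm3}e^{i\pi jx}a_j(x)$ with
$|a_j^{(i)}|\le C_i\varrho^{-0.9i}A$.

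The operator taking $\Psi$ to $\Phi$ is convolution with a kernel of Gaussian
decay. For large $X$ we have $A(x-y)\le e^{|y|}A(x)$, and also
$\varrho(x-y)^{-1}\le(1+|y|)\varrho(x)^{-1}$. Expanding $a_j$ by Taylor's formula
with a remainder of order $7$ therefore gives
\[
\Re\Phi=\Psi+\cO(\varrho^{-6}A),\qquad
\Im\Phi=A\,T(x,\varphi)+\cO(\varrho^{-6}A).
\]
Here $AT$ is obtained by applying to the $j$th term of $\Psi$ the Taylor
polynomial of degree $6$ of $\tan\frac\pi2(\xi^2-\frac14)$ at $\xi=j/2$. So $T$ is
a real trigonometric polynomial in $\varphi$ with frequencies $\pm1,\pm3$. Its
coefficients are fixed polynomials in $B,K,\gamma'$ and their derivatives.

The tangent vanishes at $j/2$ and has derivative $\pi j/2$ there. So the first
order part of $T$ is
\[
-\tfrac14\partial_\varphi\bigl(-K\Pi+\gamma'\partial_\varphi\Pi+B'\partial_B\Pi\bigr).
\]
At $\varphi=\frac\pi2$ we have $\partial_\varphi\Pi=-1$,
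$\partial_\varphi^2\Pi=4B$, and $\partial_\varphi\partial_B\Pi=0$. Hence
\[
T(x,\tfrac\pi2)=-\tfrac14K-B\gamma'+\mathcal R[K],
\]
where $\mathcal R$ collects the terms in which $a_j$ is differentiated at least
twice. For $K,\widetilde K\in\cO_{0.9}$ we have $\mathcal R[K]\in\cO_{1.8}$, and
$K-\widetilde K\in\cO_\tau$ implies
$\mathcal R[K]-\mathcal R[\widetilde K]\in\cO_{\tau+0.9}$. On $x\ge0$ define
\[
K_0=0,\qquad K_{i+1}=-4B\gamma'+4\mathcal R[K_i]-4\sigma,\qquad K=K_6 .
\]
Then
\[
T(x,\tfrac\pi2)=\sigma+\tfrac14(K_7-K_6)=\sigma+\cO(\varrho^{-6}).
\]
For $x\ge2X$ we have $K=W/x+\cO(x^{-1.8})$. As $W\to\infty$, the function $A$
decays faster than every power. So $\Psi$ and $f_0$ are Schwartz functions.

\emph{The zeros.} As $T$ has only odd frequencies, we can write
$T=T(x,\frac\pi2)\sin\varphi+T_1\cos\varphi$ with a trigonometric polynomial
$T_1$. Its coefficients and their derivatives are $\cO(W/\varrho)$. Write
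$1+B\sin2\varphi+iT_1=Qe^{i\theta}$, where $\frac12\le Q\le2$ and
$|\theta|+|\theta'|\lesssim W/\varrho$. For $x\ge0$ we obtain
\begin{equation}\label{eq:f}
\frac{f_0}A=Q\cos\varphi\,\sin(\pi x^2+\theta)+\sigma\sin\varphi\,\cos\pi x^2
+\cO(\varrho^{-6}).
\end{equation}
Near $0$ both $\theta$ and $\sigma$ vanish, so $f_0(0)=\cO(X^{-6})$. Put
\[
f=f_0-f_0(0)(1-4\pi x^2)e^{-\pi x^2}.
\]
Then $\widehat f=-f$ and $f(0)=0$. Also \eqref{eq:f} holds for $f$, which shows
that $f\ne0$.

For $n\ge1$ let $x_n$ be the solution of $\pi x^2+\theta(x)=\pi n$ near $\sqrt n$,
and put $\delta=\varrho(x_n)^{-2}$. We claim that $f$ has a zero within $3\delta$
of $x_n$.

Suppose first that $\cos\varphi$ has no zero within $2\delta$ of $x_n$. At
$x_n\pm\delta$ the first term of \eqref{eq:f} has opposite signs and modulus
$\gtrsim x_n\delta^2\gtrsim\varrho^{-4}$. The other terms are
$\cO(\varrho^{-5})$, so $f$ changes sign.

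Now suppose that $\cos\varphi(z)=0$ with $|z-x_n|\le2\delta$. Then $x_n>X$.
Otherwise $z$ would be within $\cO(\delta)$ of a half-integer, whose square has
distance $\frac14$ from $\Z$, whereas $z^2-n$ tends to $0$ as $X\to\infty$. Thus
$\sigma(x_n)\ge\varrho^{-5}$. Let $\varsigma=\sin\varphi(z)=\pm1$. At $x_n$ the
first term of \eqref{eq:f} vanishes, and $f$ has the sign $(-1)^n\varsigma$. At
$x_n+3\delta$ the first term has modulus $\gtrsim\varrho^{-4}$ and the sign
$-(-1)^n\varsigma$. This proves the claim.

The zero we have found is $\sqrt{n+\epsilon_n}$ with
\[
|\epsilon_n|\le C\,\frac{W(\sqrt n+1)}{X+\sqrt n}.
\]
This is at most $\omega_nn^{-1/2}$ for all $n$ beyond a bound independent of $X$.
It is also so for the remaining $n$ when $X$ is large enough.
\end{proof}

Taking $\omega_n=\kappa n^{1/2-\tau}$ shows that no condition
$|\epsilon_n|\le\kappa n^{-\tau}$ with $0\le\tau<\frac12$ guarantees uniqueness,
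however small $\kappa$ is.

\section{Examples}\label{sec:examples}

\subsection*{Square roots}
For $\lambda_n=\mu_n=\sqrt n$ and $4\nmid d$ the index is $-\lceil d/4\rceil$. For
$d=1$ it accounts for the single relation in Theorem~\ref{thm:RV}. By
Proposition~\ref{prop:onto} and Theorem~\ref{thm:main}, the nodes
$\sqrt{n+\frac d8+\frac14}$ give an isomorphism in every dimension.

\subsection*{Zeros of Bessel functions}
The pair of Proposition~\ref{prop:into} is injective and has index $0$. Thus, in
every dimension, the values of $f$ and $\widehat f$ at the positive zeros of
$(J_\nu-Y_\nu)(\pi r^2)$, where $\nu=\frac d4-\frac12$, determine $f\in\cS$ and can
be prescribed freely. In particular, for each sign and each of these radii there
is exactly one eigenfunction in $\cS$ that equals $1$ at that radius and vanishes
at all the others.

\subsection*{Other powers}
For $\frac1p+\frac1q=1$ the gauge $\phi(r)=r^{p-1}$ gives the nodes
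\[
\lambda_n=\Bigl(\frac{p(n+\alpha)}2\Bigr)^{1/p},\qquad
\mu_n=\Bigl(\frac{q(n+\beta)}2\Bigr)^{1/q}\qquad(\alpha,\beta\ge0).
\]
These are critical in the sense of \cite{KNS}, and Corollary~\ref{cor:formula}
gives a non-redundant interpolation formula for every $p>1$. For $d=1$ and
$\alpha=\beta=0$ the index is $-1$, so there is a non-trivial summation formula
with coefficients of polynomial growth. For instance, with $p=3$,
\[
\sum_{n\ge0}c_nf\bigl((3n/2)^{1/3}\bigr)
=\sum_{n\ge0}c_n'\widehat f\bigl((3n/4)^{2/3}\bigr)
\]
for all even Schwartz functions $f$.

\subsection*{Cases not covered}
The index jumps when $\alpha+\beta-\frac d4$ crosses an integer, and our argument
says nothing at these values. They include the unshifted square roots in
dimensions divisible by $4$. We also do not treat nodes of multiplicity two, which
occur in \cite{CKMRV2,FGH}.

\appendix
\section{Some preliminaries on operators and special functions}\label{sec:app}

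\subsection{Weyl calculus}
We use the calculus of the metric
$|dx|^2/\langle x\rangle^2+|d\xi|^2/\langle\xi\rangle^2$; see
\cite[\S\S18.4--18.6]{Hor}, \cite{BC}, and \cite[Chapter~2]{Ler}. A \emph{weight}
is a positive function $m(x,\xi)$ that changes by a bounded factor when
$\langle x\rangle$ and $\langle\xi\rangle$ change by a factor at most $2$. The
class $S(m)$ is defined by
\[
|\partial_x^i\partial_\xi^jb|\le C_{ij}\,m\,\langle x\rangle^{-|i|}\langle\xi\rangle^{-|j|}.
\]
The Weyl quantisation $\Op(b)$ is normalised by $\Op(\xi)=D$. Real symbols give
symmetric operators, and conjugation by the Fourier transform replaces $b(x,\xi)$
by $b(-\xi,x)$. Put $h=\langle x\rangle^{-1}\langle\xi\rangle^{-1}$. There are
Sobolev norms $\|\cdot\|_m$ for which the following statements hold. The constants
depend only on the constants of the weights and on finitely many seminorms of the
symbols.

\begin{itemize}
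\item[(W1)] If $b\in S(m)$ and $b'\in S(m')$, then
$\Op(b)\Op(b')-\Op(bb')$ has symbol in $S(mm'h)$, and $\Op(b)^2-\Op(b^2)$ has
symbol in $S(m^2h^2)$.
\item[(W2)] If $b\in S(m)$, then $\|\Op(b)f\|_{m'}\lesssim\|f\|_{mm'}$. If
$b\in S(m^2)$, then $|\langle\Op(b)f,f\rangle|\lesssim\|f\|_m^2$. If $m\in S(m)$,
then $\|f\|_m\lesssim\|\Op(m)f\|+\|f\|_{mh}$.
\item[(W3)] The quantity $\|f\|_m^2$ is the integral of $m^2$ against a positive
measure that depends only on $f$. If $m$ depends only on $x$, then
$\|f\|_m\asymp\|mf\|$. If $m$ depends only on $\xi$, then
$\|f\|_m\asymp\|m\widehat f\|$.
\end{itemize}

\subsection{Bessel functions}
We refer to \cite{Wat}. In terms of $u=r^{(d-1)/2}f$, the Fourier transform of a
radial function is given by the real unitary involution
\begin{equation}\label{eq:hankel}
\mathcal Hu(\rho)=\int_0^\infty\mathcal J(2\pi r\rho)u(r)\,dr,\qquad
\mathcal J(z)=\sqrt{2\pi z}\,J_{d/2-1}(z).
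\end{equation}
The function $\mathcal J$ is $z^{(d-1)/2}$ times an entire function. For $z\ge1$,
\begin{equation}\label{eq:bessel}
\mathcal J(z)=\sum_\pm e^{\pm i(z-(d-1)\pi/4)}\bigl(1+\cO(z^{-1})\bigr),
\end{equation}
and the error terms may be differentiated any number of times.

For $\nu\ge-\frac14$ the $(n+1)$st positive zero of $J_\nu$ is
$\pi(n+\frac\nu2+\frac34)+\cO(1/n)$. By the Wronskian formula, $Y_\nu/J_\nu$
increases from $-\infty$ to $\infty$ between consecutive zeros of $J_\nu$. Before
the first zero it increases to $\infty$, starting from $-\infty$ if $\nu\ge0$ and
from $-1$ if $\nu=-\frac14$. So $J_\nu-Y_\nu$ has exactly one zero in each of
these intervals. By the asymptotic formulas for $J_\nu$ and $Y_\nu$, this zero
lies $\frac\pi4+\cO(1/n)$ before the right endpoint.

\subsection{Theta functions}
The functions
\[
\theta_{01}(z)=\sum_{n\in\Z}(-1)^ne^{i\pi n^2z},\qquad
\theta_{10}(z)=\sum_{n\in\Z}e^{i\pi(n+1/2)^2z}
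\]
have no zeros in the upper half-plane. Their transformation formulas (see the
appendix of \cite{FGH}) show that $(\Im z)^{1/2}|\theta_{01}\theta_{10}|$ is
invariant under $z\mapsto-1/z$ and $z\mapsto z+2$. As $\Im z\to\infty$,
\[
|\theta_{01}\theta_{10}|(z)\sim2e^{-\pi\Im z/4},\qquad
|\theta_{01}\theta_{10}|(1-1/z)\sim|z| .
\]

\end{document}
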